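\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\mA}{{\mathbb A}}
\newcommand{\mB}{{\mathbb B}}
\newcommand{\mD}{{\mathbb D}}
\newcommand{\mF}{{\mathbb F}}
\newcommand{\mG}{{\mathbb G}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Fa}{{\mathcal F}^{\rm a}}
\newcommand{\Lp}{{\mathcal L}^+}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

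\title[The fundamental group of $p$-adic period domains]{The fundamental group of admissible $p$-adic period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every admissible $p$-adic period domain has the same profinite fundamental group as the period domain of a canonically attached anisotropic group. This gives the complete list of the simply connected ones. It includes all period domains of quasi-split groups.
\end{abstract}

\maketitle

\section{Introduction}

The $p$-adic period domains of this paper are the admissible loci, that is, the images of the period maps of Rapoport--Zink spaces \cite{RZ} and of moduli spaces of local shtukas \cite{SW2}. Gleason and Louren\c co \cite{GL} proved that they are connected, as conjectured by Hartl \cite{Har}. We study their fundamental groups. Over finite fields the corresponding question of Rapoport was answered by Orlik \cite{O}: the period domain of a simple group is either simply connected or fibres over a Drinfeld space with the same fundamental group.

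Let $G$ be a connected reductive group over $\mQ_p$. Let $C$ be a complete algebraically closed extension of $\mQ_p$, and put $\Gamma=\Gal(\overline{\mQ}_p/\mQ_p)$. An element $b\in G(\breve{\mQ}_p)$ defines a $G$-bundle $\E$ on the Fargues--Fontaine curve of $C$. Let $\mu$ be a conjugacy class of cocharacters of $G_C$. The Schubert cell $\Gr_\mu$ in the $B_{\rm dR}^+$-Grassmannian over $C$ parametrizes the modifications $\E_x$ of $\E$ of type $\mu$ at the point $\infty$. Our sign convention is that a modification of type $1$ of a line bundle lowers its degree by one. The {\it period domain} is the open subspace
$$\Fa=\{x\in \Gr_\mu\mid \E_x \text{ is trivial}\}.$$
We always assume that it is non-empty. It is a diamond in general, and an open subset of a rigid analytic flag variety if $\mu$ is minuscule. The trivializations of $\E_x$ form a $G(\mQ_p)$-torsor $\Sht_\infty\to\Fa$. We write $\pi_1$ for the profinite group which classifies finite \'etale coverings. The much larger fundamental group of de Jong \cite{dJ} is not considered here.

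The two classical examples behave in opposite ways. In the Lubin--Tate case we have $\Fa=\mP^{n-1}$, which is simply connected. In the Drinfeld case $G$ is the unit group of a division algebra, and the Drinfeld tower provides infinitely many finite coverings of $\Fa=\Omega^{(n)}$. In general $\Fa$ is smaller than the weakly admissible locus defined by invariant theory \cite{Har}, \cite{CFS}. Its complement is then not a union of algebraic subvarieties, and it may contain no classical point at all.

To state the result, let $H$ be the quasi-split inner form of $G_{\rm ad}$. We fix a maximal torus and a Borel subgroup $T\subset B\subset H$ over $\mQ_p$, with simple roots $\Delta$. Bundles under $G_{\rm ad}$ and under $H$ are equivalent \cite[III.4]{FS}, and from now on we regard $\E$ and $\E_x$ as $H$-bundles. Then $\Fa$ is the locus where $\E_x$ is semistable. We take $\mu\in X_*(T)$ dominant, and we let $\nu\in X_*(T)_\mQ$ be the dominant Harder--Narasimhan (HN) slope of $\E$. All $\E_x$ have the same degree $\kappa\in\pi_1(H)_\Gamma$, which records the inner form $G_{\rm ad}$.

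For a $\Gamma$-orbit $a\subset\Delta$, let $\omega_a$ be the sum of the corresponding fundamental weights. If $I\subset\Delta$ is $\Gamma$-stable and contains $a$, let $\omega_a^I\in\mQ I$ be the analogous sum for the root system with basis $I$. We define rational numbers $\varepsilon_a$ and $\delta_a^I$ by
$$0<\varepsilon_a\leq 1,\qquad \varepsilon_a\equiv\la\omega_a,\kappa\ra \bmod \mZ,\qquad \delta_a^I=\la\omega_a-\omega_a^I,\mu-\nu\ra .$$
Let $\partial I$ be the set of simple roots outside $I$ which are adjacent to $I$ in the Dynkin diagram. We call a $\Gamma$-stable set $I$ {\it isolated} if $\la\beta,\nu\ra>0$ for all $\beta\in\partial I$. We call it {\it narrow} if it is isolated and
$$\delta_a^I+\varepsilon_a<1\quad\text{ for all orbits } a\subset I.$$
Let $H_I$ be the quasi-split adjoint group with simple roots $I$, and let $\Gr_I$ be its Schubert cell for the image of $\mu$. If $I$ is isolated, the HN reduction of $\E$ induces an $H_I$-bundle $\E_I$. We denote by $\Fa_I\subset\Gr_I$ the locus of its semistable modifications.

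\medskip
\noindent{\bf Theorem 1.} {\it There is a largest narrow subset $\Sigma\subset\Delta$, possibly empty. It has the following properties.

\smallskip
(i) The space $\Fa_\Sigma$ is a period domain for an anisotropic inner form $G_\Sigma$ of $H_\Sigma$. We have $G_\Sigma(\mQ_p)=\prod_i D_i^\times/F_i^\times$ for central division algebras $D_i$ over $p$-adic fields $F_i$.

\smallskip
(ii) There is a natural surjection $\Fa\to\Fa_\Sigma$, and it induces an isomorphism
$$\pi_1(\Fa)\xrightarrow{\ \sim\ }\pi_1(\Fa_\Sigma).$$

(iii) If $\la\alpha,\mu\ra=0$ for all $\alpha\in\Sigma$, then $\pi_1(\Fa)=\{1\}$. Otherwise $\pi_1(\Fa)$ has infinite image in the compact group $G_\Sigma(\mQ_p)$.}

\medskip
\noindent{\bf Corollary 2.} {\it If $G$ is quasi-split, then $\Fa$ is simply connected for all $b$ and $\mu$. If $b$ is basic, then $\Fa$ is simply connected if and only if $\mu$ has trivial image in every anisotropic simple factor of $G_{\rm ad}$.}

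\medskip
Thus the period domains of anisotropic groups play the role which the Drinfeld spaces play in \cite{O}. As in that paper, we do not compute the fundamental groups of these exceptional spaces themselves. For non-basic $b$ the group $G_\Sigma$ need not be a subquotient of $G$, see Example \ref{example}.

As an application we obtain a universal property of the Rapoport--Zink tower. Let $b$ be basic, and let $J$ be the inner form of $G$ attached to $b$. For an open subgroup $K\subset G(\mQ_p)$ put $\Sht_K=\Sht_\infty/K$. By an equivariant covering of $\Sht_K$ we mean a covering of the stack $[\Sht_K/J(\mQ_p)]$.

\medskip
\noindent{\bf Corollary 3.} {\it Suppose that $\mu$ has trivial image in every anisotropic simple factor of $J_{\rm ad}$. Then $\Lambda\mapsto(\Sht_\infty\times\Lambda)/K$ is an equivalence between finite continuous $K$-sets and $J(\mQ_p)$-equivariant finite \'etale coverings of $\Sht_K$.}

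\medskip
For the Drinfeld space this is due to Scholze and Weinstein \cite[\S7.3]{SW1}. We use their duality argument, with Corollary 2 in place of the simple connectedness of $\mP^{n-1}$.

As in \cite{O}, the proof of Theorem 1 locates the boundary components of codimension one and removes the others by purity. For the first step we refine the dimension estimate of \cite{GL}. For the second we need purity for arbitrary closed subsets of codimension two in certain diamonds, including for coverings of degree divisible by $p$. This is Theorem \ref{purity}. The closest earlier result known to us is due to Fargues \cite[Thm.~7.12]{F}, who treats profinite sets of rational points in smooth rigid spaces of dimension at least three. The related problem of extending local systems from the semistable locus of $\Bun_G$ is studied in \cite{HI}.

\section{Some preparations}

We first set up a notion of dimension, and then collect some facts on parabolic reductions.

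Fix a prime $\ell\neq p$. A {\it space} is a locally spatial diamond which is partially proper and locally of finite $\rm dim.trg$ over $\Spd C$, cf.\ \cite{S2}. Subsets of spaces are taken to be stable under specialization and generization, unless they are said to be quasi-compact open. {\it Smooth} means $\ell$-cohomologically smooth, and smooth spaces are assumed to be of pure $\ell$-dimension. All stacks are base changed to $\Spd C$. The letter $C'$ denotes a complete algebraically closed extension of $C$.

For an extension $K/C$ of valued fields, with residue fields $\tilde K/\tilde C$, put
$$\tau(K/C)={\rm trdeg}(\tilde K/\tilde C)+\dim_\mQ\big((|K^\times|/|C^\times|)\otimes\mQ\big).$$
This number is additive in towers. A maximal point $z$ of a space is the quotient of $\Spd C(z)$ by a profinite group $G_z$, which acts faithfully on the algebraically closed field $C(z)$ \cite[\S21]{S2}. For a subset $Z$ of a space we define
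$$\dim Z=\sup\,\{\tau(C'(z)/C')\mid C'\supset C,\ z\in Z_{C'} \text{ maximal}\}.$$
(Transcendence degrees of residue fields are used in a similar way in \cite[\S4.2]{CS}.) The dimension of a union is the supremum of the dimensions, and the dimension of an image is at most that of the source. Quasi-pro-\'etale surjections preserve dimensions. By additivity,
\begin{equation}\label{fibres}
\dim f^{-1}(Z)\leq\dim Z+e
\end{equation}
if the geometric fibres of $f$ have dimension $\leq e$. Equality holds if all fibres are smooth rigid spaces of dimension $e$, as one sees by taking Gauss points.

\begin{prop}\label{dimension}
A space $Z$ has dimension $\leq n$ if and only if $H^i_c(Z_{C'},\mathcal G)=0$ for all $C'$, all \'etale sheaves $\mathcal G$ of $\mF_\ell$-vector spaces and all $i>2n$.
\end{prop}

\begin{proof}
Suppose that $\dim Z\leq n$. The group $H^i_c(Z_{C'},\mathcal G)$ is a filtered colimit of groups $H^i$ of sheaves on the closures $\overline V$ of quasi-compact open subsets. These closures are spatial because $Z$ is partially proper. By \cite[Prop.~21.11]{S2} it suffices to bound by $n$ the Krull dimension of $\overline V$ and the numbers ${\rm cd}_\ell\, G_z$. The specializations of $z$ come from valuations on the residue field of $C'(z)$ which are trivial on that of $C'$. This gives the first bound. By the proof of \cite[Prop.~21.16]{S2} there are closed normal subgroups $G_2\subset G_1\subset G_z$ with the following properties: $G_2$ is pro-$p$, the group $G_1/G_2$ is a compact group of characters of $|C'(z)^\times|/|C'^\times|$ with values in roots of unity, and $G_z/G_1$ acts faithfully on the residue field. Hence ${\rm cd}_\ell(G_z/G_1)$ and ${\rm cd}_\ell(G_1/G_2)$ are bounded by the two summands of $\tau$. This gives the second bound.

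For the converse, let $z$ be a maximal point of $Z$, after a base change of $C$. Put $K=C(z)$ and $m=\tau(K/C)$. We construct a sheaf on $Z_K$ with $H_c^{2m}\neq0$. Choose $t_1,\ldots,t_m\in K^\times$ lifting a transcendence basis of $\tilde K/\tilde C$ and a basis of $|K^\times|/|C^\times|$. The norm of $K$ restricts to a Gauss norm on $C[t_1,\ldots,t_m]$. Let $K_0\subset K$ be the completion of $C(t_1,\ldots,t_m)$. Let $D$ be the open polydisc over $K$ with centre $t=(t_i)$, radii $|t_i|$ and coordinates $s=(s_i)$. The substitution $t\mapsto s$ defines a map $D\to\Spd K_0$, and on $D$ we have
\begin{equation}\label{close}
|h(s)-h(t)|<|h|\quad\text{ for all } h\in K_0^\times .
\end{equation}
Put $W=D\times_{\Spd K_0}\Spd K$. The projection $q:W\to D$ is proper, since the residue extension of $K/K_0$ is algebraic. Moreover $W$ is open in $\Spd K\times_{\Spd C}\Spd K$. So there is a partially proper quasi-pro-\'etale map $g:W\to Z_K$. The complex $Rg_!\mF_\ell$ is a sheaf \cite[Thm.~22.11]{S2}, and it remains to show that $H_c^{2m}(W,\mF_\ell)\neq 0$.

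By proper base change, $Rq_*\mF_\ell$ is the pullback to $D$ of the module of locally constant functions on the absolute Galois group of $K_0$. Every tamely ramified extension of $K_0$ splits over $D$. This follows from (\ref{close}) and Hensel's lemma, applied first to unramified extensions and then to roots of order prime to $p$. Hence the monodromy of $Rq_*\mF_\ell$ lies in the wild inertia group, which is pro-$p$. Averaging over this group splits the inclusion $\mF_\ell\to Rq_*\mF_\ell$. Therefore $H_c^{2m}(D,\mF_\ell)\neq0$ is a direct summand of $H_c^{2m}(W,\mF_\ell)$.
\end{proof}

The second assertion below is a form of Hansen's connectedness criterion \cite[Cor.~4.11]{Han}.

\begin{cor}\label{connected}
A non-empty smooth space $X$ of $\ell$-dimension $d$ has dimension $d$. Let $Z\subset X$ be closed of codimension $\geq1$. Then a finite \'etale covering of $X$ and its restriction to $X\setminus Z$ have the same open and closed subsets. In particular, restriction of coverings is fully faithful and preserves connectedness.
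\end{cor}

\begin{proof}
The dualizing complex is $\mathcal D[2d]$ for a local system $\mathcal D$ of rank one, and $H^i_c(X,\mathcal G)^\vee={\rm Ext}^{2d-i}(\mathcal G,\mathcal D)$. This vanishes for $i>2d$, also after base change, and it is non-zero for $i=2d$ and $\mathcal G=\mathcal D$. So $\dim X=d$. Next, $H^i_c(Z,\mathcal D)=0$ for $i\geq 2d-1$. By excision and duality we get $H^0(X,\mF_\ell)=H^0(X\setminus Z,\mF_\ell)$. The same applies to any finite \'etale covering of $X$. Full faithfulness follows by considering graphs of morphisms.
\end{proof}

We turn to bundles. For a standard parabolic subgroup $Q=LU_Q$ of $H$ over $\mQ_p$, let $\Delta_L$ be the set of simple roots of $L$. Let $\pr_L$ be the projection on $X_*(T)_\mQ$ given by averaging over $\Gamma$ and the Weyl group $W_L$. We write $v\geq0$ if $\la\omega_a,v\ra\geq0$ for all orbits $a$. For $a\subset I$ we have
\begin{equation}\label{weights}
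\omega_a-\omega_a^I=\sum\nolimits_{\beta\in\partial I}c_{a,\beta}\,\omega_\beta,\qquad c_{a,\beta}=-\la\omega_a^I,\beta^\vee\ra\geq0 .
\end{equation}
It follows that $\pr_L(v)\geq 0$ if and only if $\la\omega_a,v\ra\geq0$ for all $a\not\subset\Delta_L$.

An $L$-bundle or $Q$-bundle has a degree in $\pi_1(L)_\Gamma$. Its {\it slope} is $\pr_L(\lambda)$, where $\lambda\in X_*(T)$ lifts the degree. An {\it $a$-reduction} of an $H_I$-bundle is a reduction to the maximal standard parabolic subgroup attached to $a\subset I$. If it has slope $\theta$, we call $\la\omega^I_a,\theta\ra$ its degree. Every $a$-reduction of $\E_x$ has degree $\equiv\varepsilon_a \bmod \mZ$. We use the following known facts.

\smallskip
(B1) Over a geometric point, a bundle under a reductive group is determined by its degree and its HN slope. An $H_I$-bundle is semistable if and only if all its $a$-reductions have degree $\leq0$. See \cite[III.2, III.4]{FS}.

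\smallskip
(B2) The stack $\Bun_L$ is smooth of dimension $0$. A Newton stratum with HN slope $\theta$ is smooth of dimension $-\la2\rho_L,\theta\ra$. The HN reduction identifies it with an open substack of the stack of bundles under the corresponding parabolic subgroup of $L$. It is the classifying stack of a group $\tilde J^{>0}\rtimes J(\mQ_p)$, where $J$ is reductive and $\tilde J^{>0}$ is smooth, and trivial in the semistable case. See \cite[III.5, IV.1.19, IV.1.22]{FS} and \cite[\S2.3]{GL}.

\smallskip
(B3) The map $\Bun_Q\to\Bun_L$ is smooth. See \cite{Ham} and \cite[\S2.3]{GL}.

\smallskip
(B4) Let $Q\subset Q'$ be standard, with Levi subgroups $L\subset L'$. Let $\theta$ be a slope for $L$ with $\la\alpha,\theta\ra<0$ for all $\alpha\in\Delta_{L'}\setminus\Delta_L$. Then $\Bun_Q\to\Bun_{Q'}$ is smooth on the open locus where the $L$-bundle is semistable of slope $\theta$. This follows from \cite[Thm.~V.3.7]{FS}, because $\Bun_Q=\Bun_{Q\cap L'}\times_{\Bun_{L'}}\Bun_{Q'}$.

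\smallskip
Let $P=MU_P$ be the standard parabolic subgroup whose Levi subgroup is the centralizer of $\nu$, and let $\E_P$ be the HN reduction of $\E$. We trivialize $\E_P$ over $B_{\rm dR}^+(C)$ and fix a uniformizer $\xi$ of this ring. Writing $\Lp$ for positive loop groups, we have $\Gr_\mu=\Lp H\cdot\mu(\xi)$. Put
$$O_Q=\Lp Q\cdot\mu(\xi)\subset\Gr_\mu .$$
Let $P_\mu^-$ be the parabolic subgroup of $H_C$ whose roots pair non-positively with $\mu$. Reduction modulo $\xi$ gives a smooth map $\Gr_\mu\to H/P_\mu^-$ \cite[VI.2.4]{FS}. The kernel of $\Lp H\to H$ is the product of its intersections with $\Lp U_B$ and $\Lp B^-$, and the latter group fixes $\mu(\xi)$. Hence $O_Q$ is the preimage of the open $Q$-orbit. In particular $O_B$ is open, its complement has codimension $\geq1$, and $O_Q$ is the union of the $L(C)$-translates of $O_B$.

Let $I$ be a $\Gamma$-stable union of connected components of $\Delta_L$. The projection $Q\to H_I$ gives a map $f_I:O_Q\to\Gr_I$. Let $O_{B,I}\subset \Gr_I$ be the analogue of $O_B$. By a {\it tower} we mean a finite composition of torsors under the additive group $\mG_a=(\mA^1_C)^\diamondsuit$.

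\begin{lem}\label{tower}
The maps $O_B\to O_{B,I}\to\Spd C$ are towers. Consequently $f_I$ is smooth.
\end{lem}

\begin{proof}
List the positive roots $\gamma_1,\gamma_2,\ldots$, first those in $\mZ I$ and then the others, in each case by increasing height. Put $N_{j,k}=U_{\gamma_j}(\xi^k\mB_{\rm dR}^+)\prod_{i>j}\Lp U_{\gamma_i}$. These groups are normal in $\Lp U_B$, and $N_{j,k}/N_{j,k+1}\cong\mG_a$ is central in $\Lp U_B/N_{j,k+1}$. The stabilizer of $\mu(\xi)$ in $\Lp U_B$ is $\prod_\gamma U_\gamma(\xi^{\la\gamma,\mu\ra}\mB^+_{\rm dR})$. So $N_{j,k+1}\backslash O_B\to N_{j,k}\backslash O_B$ is a $\mG_a$-torsor for $0\leq k<\la\gamma_j,\mu\ra$. These torsors compose to the two maps. The last assertion follows by translation.
\end{proof}

Let $Q\supset P$. A point $x\in O_Q$ is a modification $\E_{x,Q}$ of the $Q$-bundle $\E_Q$, of slope $\pr_L(\nu-\mu)$. We write $\E_{x,L}$ and $\E_{x,I}$ for the induced bundles under $L$ and $H_I$. The latter is the modification of $\E_I$ at $f_I(x)$. In the opposite direction, $\Lp U_Q$ fixes the point $\mu(\xi)^{-1}$, so that
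\begin{equation}\label{inverse}
\Lp Q\cdot\mu(\xi)^{-1}\cong\Lp L\cdot\mu(\xi)^{-1}.
\end{equation}
Thus the modifications of type $-\mu$ of a $Q$-bundle correspond bijectively to those of the induced $L$-bundle.

The next lemma is a variant of the standard argument for Mazur's inequality and the Hodge--Newton decomposition, cf.\ \cite{Ko}.

\begin{lem}\label{mazur}
For $a\not\subset\Delta_M$ we have $\la\omega_a,\mu-\nu\ra\geq1-\varepsilon_a\geq0$. If $Q\supset P$ and $\la\omega_a,\mu-\nu\ra<1$ for all $a\not\subset\Delta_L$, then $\Fa\subset O_Q$.
\end{lem}

\begin{proof}
Let $x\in\Fa(C')$. We may represent $x$ by $g\mu(\xi)$ with $g\in H(B^+_{\rm dR})$, and also by $u\lambda(\xi)$ with $u\in U_B(B_{\rm dR})$ and $\lambda\in X_*(T)$. Then $\E_P$ induces a reduction of $\E_x$ of slope $\pr_M(\nu-\lambda)$. By semistability,
\begin{equation}\label{bound}
\la\omega_a,\mu-\lambda\ra\leq\la\omega_a,\mu-\nu\ra\quad\text{ for } a\not\subset\Delta_M .
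\end{equation}
The left side is an integer, since $\mu-\lambda$ lies in the coroot lattice.

Let $v$ be a highest weight vector in an irreducible representation of highest weight $\chi$. The vector $\mu(\xi)^{-1}g^{-1}v$ has the same $\xi$-adic valuation as $\lambda(\xi)^{-1}v$, namely $-\la\chi,\lambda\ra$. Hence $\la\chi,\mu-\lambda\ra\geq0$. So the right side of (\ref{bound}) is non-negative. It is congruent to $-\varepsilon_a$, which gives the first assertion.

In the situation of the second assertion, the left side of (\ref{bound}) vanishes for all $a\not\subset\Delta_L$. Take $\chi$ with stabilizer $W_L$. Then $\la\chi,\mu-\lambda\ra=0$. Therefore the reduction of $g^{-1}v$ modulo $\xi$ has a non-zero component of $\mu$-weight $\la\chi,\mu\ra$. If $g \bmod \xi$ lies in $BwP_\mu^-$, this forces $\la\chi,w\mu\ra=\la\chi,\mu\ra$, that is, $w\mu\in W_L\mu$. So $x\in O_Q$.
\end{proof}

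By (\ref{weights}) we obtain $\delta_a^I\geq0$ for isolated $I$. Choose $\lambda_0\in X_*(T)$ lifting the degree of $\E_{x,P}$ for $x\in O_P$. It lifts $\kappa$, and $\pr_M(\lambda_0)=\pr_M(\nu-\mu)$. Hence
\begin{equation}\label{congruence}
\la\omega_a^I,\lambda_0\ra\equiv\delta_a^I+\varepsilon_a \bmod\mZ\quad\text{ for isolated } I .
\end{equation}

\begin{lem}\label{transfer}
Let $A\subset I$ be isolated and $x\in O_Q$, where $\Delta_L$ contains $A\cup\Delta_M$ and is disjoint from $\partial A\cup\partial I$. An $a$-reduction of $\E_{x,A}$ of degree $y$ induces an $a$-reduction of $\E_{x,I}$ of degree $y-\delta_a^A+\delta_a^I$.
\end{lem}

\begin{proof}
The given reduction yields a reduction of $\E_{x,Q}$ to the standard parabolic subgroup with Levi roots $\Delta_L\setminus a$. Its slope $\theta$ satisfies $\la\omega_a^A,\theta\ra=y$, and $\la\omega_n,\theta\ra=\la\omega_n,\nu-\mu\ra$ for the orbits $n\not\subset\Delta_L$. By (\ref{weights}) we get $\la\omega_a^I,\theta\ra-\delta_a^I=\la\omega_a,\theta\ra=y-\delta_a^A$.
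\end{proof}

\section{A purity theorem}

Discs over $C$ are not simply connected. However, their coverings split on smaller discs in a uniform way, by a theorem of Dwork--Robba \cite{DR} and L\"utkebohmert \cite[\S2]{L}.

\begin{thm}\label{split}
For every $N$ there is a radius $R>1$, depending only on $N$ and $p$, with the following property. Over any $C'$, a finite \'etale covering of degree $N$ of the closed disc $\mD_R$ of radius $R$ is trivial over the closed unit disc $\mD$.
\end{thm}

By rescaling it follows that $\mA^1_{C'}$ is simply connected. We shall compare the fibres of a covering at two general points by moving along the line through them.

\begin{thm}\label{purity}
Let $f:X\to S$ be a tower over a smooth space. Let $Z\subset X$ be closed of codimension $\geq2$, and put $U=X\setminus Z$. Then every finite \'etale covering $Y\to U$ of constant degree is the pullback of a finite \'etale covering of $f(U)$.
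\end{thm}

\begin{proof}
The fibres over the closed set $S\setminus f(U)$ are contained in $Z$. For a $\mG_a$-torsor this set therefore has codimension $\geq2$ in $S$, by the case of equality in (\ref{fibres}). By induction we may thus assume that $f$ is a $\mG_a$-torsor. Put $d=\dim S$, so that $\dim Z\leq d-1$. The map $U\to f(U)$ is smooth and surjective, hence a v-cover. Finite \'etale coverings satisfy v-descent \cite[Prop.~9.7]{S2}. So it suffices to construct a descent datum for $Y$.

Let $U_2=U\times_SU$, with projections $p_1,p_2$, and consider
$$h:U_2\times\mA^1\to X,\qquad h(x,x',t)=x+t(x'-x).$$
For $t\neq1$ the point $x$ is determined by $(h,x',t)$, and for $t\neq0$ the point $x'$ is determined by $(h,x,t)$. Hence the fibres of $h$ have dimension $\leq 2$, and $\dim h^{-1}(Z)\leq d+1$. Let $R$ be the radius attached to the degree of $Y$. The closure $\overline{\mD}_R$ of $\mD_R$ in $\mA^1$ is proper over $\Spd C$. Therefore the image $Z'\subset U_2$ of $h^{-1}(Z)\cap(U_2\times\overline{\mD}_R)$ is closed. Its dimension is at most $d+1$, whereas $U_2$ is smooth of dimension $d+2$.

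The covering $h^*Y$ is defined on $(U_2\setminus Z')\times\mD_R$. By Theorem \ref{split} it is trivial on the geometric fibres of $(U_2\setminus Z')\times\mD\to U_2\setminus Z'$. Since $\mD$ is quasi-compact, a trivialization on a fibre spreads out to an \'etale neighbourhood in the base \cite[Prop.~11.23]{S2}. Since $\mD$ is connected, there is then a unique isomorphism $p_1^*Y\cong h^*Y$ over $(U_2\setminus Z')\times\mD$ which is the identity at $t=0$. At $t=1$ it gives an isomorphism $\varphi:p_1^*Y\to p_2^*Y$ over $U_2\setminus Z'$. By Corollary \ref{connected}, $\varphi$ extends to $U_2$.

It remains to check the cocycle condition on $U_3=U\times_SU\times_SU$. The locus where it fails is open and closed, hence empty or of dimension $d+3$. Let $s$ be a geometric point of $S$ outside $f(Z)$. Then $Y$ is trivial on $X_s\cong\mA^1$, and over $s$ the map $\varphi$ is the identification of fibres given by a trivialization. So the condition holds over $s$. Hence it can fail only on the preimage of $f(Z)$, which has dimension $\leq d+2$ by (\ref{fibres}). It therefore holds everywhere.
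\end{proof}

\section{The proof of Theorem 1}

We begin with the structure of narrow sets. Say that $A\subset\Delta$ is {\it of inner type $A_{r-1}$} if $\Gamma$ permutes its connected components transitively, each component is of type $A_{r-1}$, and the stabilizer of a component acts trivially on it. We then number the orbits $a_1,\ldots,a_{r-1}$ along the diagram and put $\delta_j=\delta^A_{a_j}$ and $\varepsilon_j=\varepsilon_{a_j}$. Modulo the root lattice we have $\omega^A_{a_j}\equiv j\omega^A_{a_1}$ and $r\omega^A_{a_1}\equiv0$. If $A$ is isolated, (\ref{congruence}) therefore gives an integer $u$ with
\begin{equation}\label{unit}
\delta_j+\varepsilon_j\equiv ju/r \bmod\mZ\qquad(0<j<r).
\end{equation}
Here $H_A={\rm Res}_{F/\mQ_p}{\rm PGL}_r$ for some field $F$, and $u \bmod r$ is the degree of the bundles $\E_{x,A}$.

\begin{lem}\label{narrow}
(i) Let $A$ be a $\Gamma$-orbit of connected components of a narrow set. Then $A$ is of inner type $A_{r-1}$ for some $r$, the integer $u$ is prime to $r$, and $\la\omega_n,\mu-\nu\ra<1$ for every orbit $n\subset\partial A$.

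(ii) Let $A$ be isolated and of inner type $A_{r-1}$. If $\delta_i+\varepsilon_i=1/r$ for some $i$, then $A$ is narrow.

(iii) The union of two narrow sets is narrow.
\end{lem}

\begin{proof}
(i) The set $A$ is itself narrow. By (\ref{congruence}), no $\omega_a^A$ lies in the root lattice. The highest short root of an irreducible root system is a fundamental weight, except in type $A$, where it is the sum of the first and the last fundamental weight. If $A$ were not of inner type $A_{r-1}$, the sum of the highest short roots of its components would thus be one of the $\omega_a^A$, which is impossible. Since $0<\delta_j+\varepsilon_j<1$ for all $j$, the integer $u$ is prime to $r$. So $\delta_j+\varepsilon_j=1/r$ for some $j$, and then $\delta_j<1/r$. All entries of the inverse Cartan matrix of type $A_{r-1}$ are $\geq1/r$. Hence $c_{a_j,\beta}\geq1/r$ for $\beta\in\partial A$. Now (\ref{weights}) and Lemma \ref{mazur} give $\la\omega_n,\mu-\nu\ra\leq r\delta_j<1$.

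(ii) Put $\delta_0=\delta_r=0$. The function $j\mapsto\delta_j$ is concave. Indeed, by (\ref{weights}) it is a non-negative combination of the functions $j\mapsto c_{a_j,\beta}$, whose second differences are $\sum_{\alpha\in a_j}\la\alpha,\beta^\vee\ra\leq0$. By (\ref{unit}) we have $iu\equiv1 \bmod r$. Suppose that $\delta_j+\varepsilon_j\geq1$, and let $m\equiv ju \bmod r$ with $0<m<r$. Then $\delta_j+\varepsilon_j\geq1+m/r$, so $\delta_j\geq m/r$. From $j\equiv mi$ and $r-j\equiv m(r-i) \bmod r$ we get $j\leq mi$ and $r-j\leq m(r-i)$. By concavity,
$$\delta_i\geq\delta_j\cdot\min\Big(\frac ij,\frac{r-i}{r-j}\Big)\geq\frac1r .$$
This contradicts $\varepsilon_i>0$.

(iii) We use the following consequence of (\ref{weights}). If $v\in X_*(T)_\mQ^\Gamma$ satisfies $\la\alpha,v\ra\geq0$ for $\alpha\in I$ and $\la\omega_\beta,v\ra\geq0$ for $\beta\notin I$, then $v\geq0$.

Let $I_1,I_2$ be narrow. Their union $I_3$ is isolated. Put $v_0=\pr_M(\mu-\nu)$, and let $v_k$ be the average of $v_0$ over the Weyl group of $I_k$. Then $\la\omega_a,v_k\ra$ equals $\delta_a^{I_k}$ if $a\subset I_k$, and $\la\omega_a,v_0\ra$ otherwise. Let $k\in\{1,2\}$. For $a\subset I_k\setminus\Delta_M$ we have $\delta_a^{I_k}<1-\varepsilon_a\leq\la\omega_a,v_0\ra$ by Lemma \ref{mazur}. Applying the above remark to $v_0-v_k$ and $I_k\cap\Delta_M$, we obtain $v_k\leq v_0$.

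Let $w$ be the coefficientwise minimum of $v_1$ and $v_2$ in the basis of simple coroots. For $\alpha\in I_3$, the inequalities $v_k\leq v_0$ show that the minimum at $\alpha$ is attained for an index $k$ with $\alpha\in I_k$. The off-diagonal Cartan integers are $\leq0$, so $\la\alpha,w\ra\geq\la\alpha,v_k\ra=0$. Applying the remark to $w-v_3$ and $I_3$, we obtain $v_3\leq w$. Hence $\delta_a^{I_3}\leq\delta_a^{I_k}$ for $a\subset I_k$, and $I_3$ is narrow.
\end{proof}

In particular there is a largest narrow set $\Sigma$. Next we describe the Newton strata of codimension one.

\begin{lem}\label{divisor}
Let $\theta$ be the HN slope of an $L$-bundle, and suppose that $\la2\rho_L,\theta\ra=1$. Then the roots in $\Delta_L$ which are positive on $\theta$ form a single orbit $a$. The union $A$ of the connected components of $\Delta_L$ meeting $a$ is of inner type $A_{r-1}$ for some $r$, and $\la\omega_a^A,\theta\ra=1/r$.
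\end{lem}

\begin{proof}
Let $L'$ be the centralizer of $\theta$ in $L$, so that $\theta=\pr_{L'}(\lambda)$ with $\lambda\in X_*(T)$. Group the positive roots of $L$ outside $L'$ according to their restrictions to the maximal split central torus of $L'$. The sum of each group is a $\mQ_p$-rational character of $L'$. Its pairing with $\theta$ is thus a positive integer. These integers add up to $1$, so there is only one group. It follows that $\Delta_L\setminus\Delta_{L'}$ is a single orbit $a$. By looking at highest roots, we also see that $a$ contains only one vertex of each component of $A$.

Let $r-1$ be the rank of these components and let $\alpha\in a$. We have $2\rho_L-2\rho_{L'}=k\omega_a^A$ with $k=2-\la2\rho_{L'},\alpha^\vee\ra$. For each of the $r-2$ other vertices in the component of $\alpha$, consider the path from this vertex to $\alpha$, with $\alpha$ omitted. Its sum is a root of $L'$ which pairs negatively with $\alpha^\vee$. Hence $k\geq r$.

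Let $e$ be the order of $\omega_a^A$ modulo $\mZ A$. Since $1=k\la\omega_a^A,\theta\ra=k\la\omega_a^A,\lambda\ra$, we have $e\geq k$. For an irreducible root system of rank $r-1$, the index of the root lattice in the weight lattice is at most $r$, with equality only in type $A_{r-1}$. So the type is $A_{r-1}$ and $e=k=r$. Suppose that the stabilizer of the component acted non-trivially on it. Then $\alpha$ would be its middle vertex, and so $r=e=2$. But the diagram $A_1$ has no non-trivial automorphism.
\end{proof}

Part (i) of the next proposition, and the induction used to prove it, are due to Gleason and Louren\c co \cite[\S2.3]{GL}.

\begin{prop}\label{induction}
Let $Q=LU_Q$ be standard. Let $X$ be a smooth space with a smooth map to the part of $\Bun_Q$ of some slope $\theta\leq0$. Let $Z\subset X$ be the locus where the induced $H$-bundle is not semistable.

(i) The codimension of $Z$ is $\geq1$.

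(ii) Suppose that for every standard Levi subgroup $L'\supset L$ and every point of $X$, the HN slope $\theta'$ of the induced $L'$-bundle satisfies $\theta'\leq0$ whenever $\la2\rho_{L'},\theta'\ra=1$. Then the codimension of $Z$ is $\geq2$.
\end{prop}

\begin{proof}
We prove first (i) and then (ii), each by descending induction on $L$. Stratify $X$ by the isomorphism class of the $L$-bundle. By (B2) and (B3), a stratum with HN slope $\theta'$ is a smooth space of codimension $\la2\rho_L,\theta'\ra$.

Let $X^{ss}$ be the open part where the $L$-bundle is semistable. If $\theta=0$, then over $X^{ss}$ the adjoint bundle of the $H$-bundle is an extension of semistable bundles of slope $0$. So $Z\cap X^{ss}$ is empty. This covers the case $L=H$. If $\theta\neq0$, then $\theta$ is not dominant, because $\theta\leq0$. Choose an orbit $a$ of simple roots which are negative on $\theta$, and define $Q'$ by $\Delta_{L'}=\Delta_L\cup a$. By (B4) the map $X^{ss}\to\Bun_{Q'}$ is smooth, and its slope is $\pr_{L'}(\theta)\leq0$. By induction, $Z\cap X^{ss}$ has the required codimension. This proves (i).

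For (ii) it remains to consider a stratum $X'$ of codimension one, with HN slope $\theta'$. The HN reduction of the $L$-bundle refines the $Q$-bundle to a $Q''$-bundle for some standard $Q''\subset Q$. By (B2) and base change, the resulting map $X'\to\Bun_{Q''}$ is smooth. Its slope is $\theta'\leq0$. By (i), $Z\cap X'$ has codimension $\geq1$ in $X'$.
\end{proof}

Put $O'=O_P\cap f_\Sigma^{-1}(\Fa_\Sigma)$. This is the open subset of $O_P$ where $\E_{x,\Sigma}$ is semistable.

\begin{prop}\label{codim}
The set $O_P\setminus\Fa$ has codimension $\geq1$ in $O_P$. The set $O'\setminus\Fa$ has codimension $\geq2$.
\end{prop}

\begin{proof}
Consider the stack of modifications of $P$-bundles with relative position in $\Lp P\,\mu(\xi)\,\Lp P$. The map to $\Bun_P$ given by the modified bundle is smooth, since by (\ref{inverse}) it is locally a product with a Schubert cell of $M$. By (B2), the locus where the original bundle is isomorphic to $\E_P$ is open and equal to $[O_P/\tilde J]$, where $\tilde J=\tilde J^{>0}\rtimes J(\mQ_p)$ is the automorphism group of $\E_P$. Let $K\subset J(\mQ_p)$ be an open pro-$p$ subgroup. Since $\tilde J/K$ is smooth, the map $[O_P/K]\to\Bun_P$ is smooth.

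Embed $K$ into some ${\rm GL}_n(\mQ_p)$, and let it act by translations on the rigid space $V={\rm GL}_{n,C}$. For $O=O_P$ or $O=O'$, the quotient $X=(O\times V)/K$ is a smooth space \cite[Prop.~24.2]{S2}. It is smooth over $[O/K]$, hence over $\Bun_P$. Its slope $\pr_M(\nu-\mu)$ is $\leq0$ by Lemma \ref{mazur}. By the case of equality in (\ref{fibres}), the non-semistable locus has the same codimension in $X$ as in $O$. So the first assertion follows from Proposition \ref{induction} (i).

For the second we verify the hypothesis of Proposition \ref{induction} (ii). Let $x\in O'$ and $L\supset M$. Suppose that the HN slope $\theta$ of $\E_{x,L}$ satisfies $\la2\rho_L,\theta\ra=1$ but not $\theta\leq0$. Let $a\subset A$ be as in Lemma \ref{divisor}. Then $A$ is isolated, because $\partial A$ is disjoint from $\Delta_L\supset\Delta_M$. For orbits $n\not\subset\Delta_L$ we have $\la\omega_n,\theta\ra=\la\omega_n,\nu-\mu\ra\leq0$. So the inequality $\theta\leq0$ must fail at $a$, that is,
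$$0<\la\omega_a,\theta\ra=1/r-\delta_a^A\leq 1/r .$$
This number is the degree of an $a$-reduction of $\E_x$, so it equals $\varepsilon_a$. By Lemma \ref{narrow} (ii) the set $A$ is narrow, hence contained in $\Sigma$. We apply Lemma \ref{transfer}, with the Levi roots $A\cup\Delta_M$, to the HN reduction of $\E_{x,A}$. It gives an $a$-reduction of $\E_{x,\Sigma}$ of degree $1/r-\delta_a^A+\delta_a^\Sigma>0$. This contradicts $x\in O'$.
\end{proof}

{\it Proof of Theorem 1:} Define $Q=LU_Q$ by $\Delta_L=\Delta\setminus\partial\Sigma$, and write $f=f_\Sigma:O_Q\to\Gr_\Sigma$.

\smallskip
\noindent{\it Step 1: $f$ maps $\Fa$ to $\Fa_\Sigma$.} By Lemma \ref{narrow} (i) and Lemma \ref{mazur} we have $\Fa\subset O_Q$. Let $x\in\Fa$, and consider an $a$-reduction of $\E_{x,\Sigma}$ of degree $y$. By Lemma \ref{transfer}, applied to $\Sigma\subset\Delta$, the bundle $\E_x$ has an $a$-reduction of degree $y-\delta_a^\Sigma$. This degree is $\leq0$ and congruent to $\varepsilon_a$. Hence $y\leq\delta_a^\Sigma+\varepsilon_a-1<0$. So $\E_{x,\Sigma}$ is semistable.

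By Lemma \ref{narrow} (i), $H_\Sigma$ is a product of groups ${\rm Res}_{F/\mQ_p}{\rm PGL}_r$, and on each factor the degree of this bundle is prime to $r$. Its automorphism group $G_\Sigma(\mQ_p)$ is therefore a product of groups $D^\times/F^\times$, with $D$ a division algebra of degree $r$. This proves (i).

\smallskip
\noindent{\it Step 2: $f:\Fa\to\Fa_\Sigma$ is surjective.} Let $y\in\Fa_\Sigma(C')$. After enlarging $C'$ we may choose $x_0\in\Fa(C')$. The Schubert cell of $L$ for $\mu$ has $\Gr_\Sigma$ as a direct factor. Take the image of $x_0$ in this cell and replace its component in $\Gr_\Sigma$ by $y$. We obtain a modification of $\E_L$ with the same degree and HN slope as $\E_{x_0,L}$. By (B1) it is isomorphic to $\E_{x_0,L}$. By (\ref{inverse}) the inverse modification lifts to a modification $\E'$ of the $Q$-bundle $\E_{x_0,Q}$, with induced $L$-bundle $\E_L$. The twist of ${\rm Lie}\,U_Q$ by $\E_L$ has positive slopes, so its graded pieces have no $H^1$. Hence $\E'\cong\E_Q$, compatibly with the $L$-bundles. We obtain a point $x\in O_Q(C')$ with $f(x)=y$ and $\E_x\cong\E_{x_0}$.

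\smallskip
\noindent{\it Step 3: Comparison of coverings.} Put
$$S=O_{B,\Sigma}\cap\Fa_\Sigma,\qquad X=O_B\cap f^{-1}(S),\qquad U=O_B\cap\Fa\subset X.$$
Then $X\to S$ is a tower by Lemma \ref{tower}, and $X\setminus U$ has codimension $\geq2$ by Proposition \ref{codim}. The sets $O_B\setminus U$, $\Fa\setminus U$ and $\Fa_\Sigma\setminus S$ have codimension $\geq1$. Since $O_B$ is connected, so are $U$, $\Fa$ and $\Fa_\Sigma$, by Corollary \ref{connected} and Step 2.

A connected covering of $\Fa_\Sigma$ stays connected over $S$ by Corollary \ref{connected}. It stays connected over $X$, because $\mG_a$-torsors are open maps with connected fibres. By the same corollary it is connected over $U$, and hence over $\Fa$. Thus $\pi_1(\Fa)\to\pi_1(\Fa_\Sigma)$ is surjective.

Now let $Y$ be a finite \'etale covering of $\Fa$. By Theorem \ref{purity}, its restriction to $U$ carries a descent datum on $U\times_SU$. Since $f$ is smooth, $\Fa\times_{\Fa_\Sigma}\Fa$ is a smooth space. By (\ref{fibres}), the complement of $U\times_SU$ in it has codimension $\geq1$. By Corollary \ref{connected} the isomorphism extends to this space. The same corollary, applied to the triple product, shows that the extension satisfies the cocycle condition. By Step 2 the map $\Fa\to\Fa_\Sigma$ is a v-cover, so $Y$ descends to $\Fa_\Sigma$. Thus the map on fundamental groups is also injective. This proves (ii).

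\smallskip
\noindent{\it Step 4: The anisotropic case.} If $\mu$ is orthogonal to $\Sigma$, then $\Fa_\Sigma=\Spd C$ and $\pi_1(\Fa)=\{1\}$. Otherwise $\Gr_\Sigma$ has positive dimension. The $G_\Sigma(\mQ_p)$-torsor of trivializations over $\Fa_\Sigma$ defines a homomorphism $\pi_1(\Fa_\Sigma)\to G_\Sigma(\mQ_p)$. Suppose that its image is finite.

After enlarging $C$, choose $y\in S(C)$. The last step of the tower $O_{B,\Sigma}\to\Spd C$ gives an affine line through $y$. A sufficiently small closed disc $D$ around $y$ in this line lies in $S$, and the torsor is trivial over it. So the modified bundles form a constant family over $D$. Completing at $\infty$, we obtain $g\in H_\Sigma(\mB_{\rm dR}(D))$ such that the inclusion $D\to\Gr_\Sigma$ equals $g\cdot y$.

But all sections of $\mB_{\rm dR}$ over $D$ are constant. Indeed, by the Poincar\'e lemma \cite[\S6]{S1} the boundary map $\mathcal O(D)\to H^1(D,\xi\mB_{\rm dR}^+/\xi^2\mB_{\rm dR}^+)\cong\Omega^1(D)$ is the derivative up to sign. So a section of $\mB^+_{\rm dR}$ is constant modulo $\xi$, and one concludes by subtracting a constant, dividing by $\xi$ and repeating. Hence the inclusion $D\to\Gr_\Sigma$ is constant, which is absurd. This proves (iii). \qed

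\medskip
{\it Proof of Corollary 2:} If $G$ is quasi-split, then $\kappa=0$ and all $\varepsilon_a$ equal $1$. So $\Sigma$ is empty. Now let $b$ be basic. Then $\nu=0$, the isolated sets are the $\Gamma$-stable unions of components of $\Delta$, and all $\delta_a^I$ vanish. A narrow set corresponds to an anisotropic factor of $G_{\rm ad}$ by Theorem 1 (i). Conversely, an anisotropic simple factor is of the form ${\rm Res}_{F/\mQ_p}{\rm PGL}_1(D)$ for a division algebra $D$ \cite{Kn}. If $D$ has degree $r$, the numbers $\varepsilon_a$ of this factor are $1/r,\ldots,(r-1)/r$ in some order. So $G_\Sigma$ is the product of the anisotropic simple factors of $G_{\rm ad}$. \qed

\medskip
{\it Proof of Corollary 3:} By duality \cite[Cor.~23.3.2]{SW2}, $\Sht_\infty$ is a $J(\mQ_p)$-torsor over the period domain $\check{\mathcal F}^{\rm a}$ of a basic datum with group $J$ and cocharacter $\mu^{-1}$, compatibly with the action of $G(\mQ_p)$. Thus
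$$[\Sht_K/J(\mQ_p)]=[\check{\mathcal F}^{\rm a}/K].$$
By Corollary 2 the space $\check{\mathcal F}^{\rm a}$ is connected and simply connected. So its finite \'etale coverings are the products $\check{\mathcal F}^{\rm a}\times\Lambda$ with finite sets $\Lambda$. A descent datum to the quotient stack is the same as a continuous action of $K$ on $\Lambda$. \qed

\medskip
We end with three cases which illustrate the theorem.

\begin{eg}\label{example}
(a) Let $G={\rm GL}_5$, $\E=\mathcal O(2/5)$ and $\mu=(1,1,0,0,0)$. Up to duality this is Hartl's example \cite{Har} of a period domain which contains all classical points of a Grassmannian but is not equal to it. It is simply connected by Corollary 2.

(b) Let $\E=\mathcal O(3/5)$ and $\mu=(1,0,0,0,0)$, and let $G$ be the inner form of ${\rm GL}_5$ attached to $\mathcal O(2/5)$. The weakly admissible locus is all of $\mP^4$, since $\E$ is stable. But $\Sigma=\Delta$, so $\pi_1(\Fa)$ is infinite.

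(c) Let $\E=\mathcal O(2/3)\oplus\mathcal O(3/7)$ and $\mu=(1,0,\ldots,0)$. Let $\Fa\subset\mP^9$ be the locus where the modification is $\mathcal O(2/5)^2$. Then $G={\rm GL}_2(D)$, with $D$ of degree $5$, is isotropic. We have $\Delta\setminus\Delta_M=\{\alpha_3\}$ and $\la\omega_3,\mu-\nu\ra=1/5$, so the datum is Hodge--Newton indecomposable. Further $\varepsilon_j\equiv-2j/5$. Since $\varepsilon_5=1$, the only non-empty isolated set which can be narrow is $\{\alpha_1,\alpha_2\}$. For this set we compute
$$\delta_1+\varepsilon_1=\frac1{15}+\frac35=\frac23,\qquad\delta_2+\varepsilon_2=\frac2{15}+\frac15=\frac13 .$$
Hence $\Sigma=\{\alpha_1,\alpha_2\}$, and $\Fa_\Sigma\subset\mP^2$ is the space of modifications of $\mathcal O(2/3)$ isomorphic to $\mathcal O(1/3)$. All finite \'etale coverings of $\Fa$ come from this period domain, which belongs to a division algebra of degree $3$.
\end{eg}

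\end{document}
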